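\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sC}{\mathsf C}
\newcommand{\sR}{\mathsf R}
\newcommand{\sN}{\mathsf N}
\newcommand{\sE}{\mathsf E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\nin}{n_{\mathrm{in}}}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}

\begin{document}
\title[Wave turbulence in exponentially large boxes]{The thermodynamic regime of wave turbulence: the cubic Schr\"odinger equation in exponentially large boxes}
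\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cubic Schr\"odinger equation with coupling $\alpha$ and Gaussian data on a periodic box of size $L$, in any dimension $d\ge2$. We prove that its spectrum follows the Kolmogorov--Zakharov equation over the whole lifespan of the kinetic solution, with an error which is uniform in the range $\alpha^{-2}\le L\le\exp(|\alpha|^{-c})$. No scaling law is imposed, and the nonlinearity may be as strong as a negative power of $\log L$. The proof continues the perturbation series analytically in the coupling. It rests on a bound for skeleton diagrams whose order is as large as a power of $1/|\alpha|$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Wave turbulence theory predicts that the spectrum of a weakly nonlinear random wave field obeys a closed kinetic equation \cite{ZLF,Naz}. The prediction is meant for an essentially infinite medium: in the physical derivation the size of the box is sent to infinity first, and the nonlinearity to zero afterwards. Faou, Germain and Hani \cite{FGH} recall this procedure for the two-dimensional cubic Schr\"odinger equation, and single out its justification as a major open problem.

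The derivations of Deng and Hani require at least three space dimensions, and tie the box to the nonlinearity by a power law. In this paper we derive the kinetic equation in every dimension $d\ge2$, for as long as its solution is smooth, uniformly over all boxes whose size lies between the mean free path and the exponential of a power of it.

\subsection{Presentation of the equation}
Let $d\ge2$, $\alpha\in\R\setminus\{0\}$ and $\Z^d_L=L^{-1}\Z^d$. On $\mathbb T^d_L=\R^d/2\pi L\Z^d$ we consider
\begin{equation}\label{NLS}\tag{NLS}
i\partial_tu+\Delta u=\alpha|u|^2u,\qquad u(0,x)=L^{-d/2}\sum_{k\in\Z^d_L}\sqrt{\nin(k)}\,g_k\,e^{ik\cdot x}.
\end{equation}
Here $\nin\ge0$ is a Schwartz function and the $g_k$ are independent standard complex Gaussians. With $\fm=L^{-d}\sum\nin(k)$, we write
\[
u(t,x)=L^{-d/2}\sum_{k}a_k(t)\,e^{i(k\cdot x-|k|^2t-2\alpha\fm t)},
\]
and the equation becomes
\begin{equation}\label{modes}
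i\dot a_k=\alpha\Big(L^{-d}\sum_{p,q\in\Z^d_L}e^{2itp\cdot q}\,a_{k+p}\,\overline{a_{k+p+q}}\,a_{k+q}-2\fm a_k\Big).
\end{equation}
The prediction is that $\E|a_k(t)|^2$ is close to $n(\alpha^2t,k)$, where $n(0)=\nin$ and
\begin{equation}\label{KZ}\tag{KZ}
\partial_\tau n=4\pi\iint\delta(2p\cdot q)\,\big(n_1n_2n_3+nn_1n_3-nn_2n_3-nn_1n_2\big)\,dp\,dq .
\end{equation}
In this formula $n,n_1,n_2,n_3$ are the values at $k$, $k+p$, $k+p+q$, $k+q$.

\subsection{Small boxes vs.\ large boxes}
If the nonlinearity is weak enough compared with $1/L$, exact resonances dominate and the limit is not kinetic. It is the continuous resonant equation, found in \cite{FGH} for $d=2$ and derived in higher dimensions in \cite{BGHS1}.

For larger boxes, the onset of \eqref{KZ} was established in \cite{BGHS2}. Times close to the kinetic time $\alpha^{-2}$ were reached in \cite{CG1,CG2,DH0}. Deng and Hani then reached a small multiple of $\alpha^{-2}$ for $d\ge3$ and $\alpha=L^{-\gamma}$, first for $\gamma$ near $1$ \cite{DH1} and then for each fixed $\gamma\in(0,1)$ \cite{DH2}. In \cite{DH3} they covered the full lifespan of \eqref{KZ} under the same assumptions. The endpoint $\gamma=0$ is left out of these works; its difficulty is discussed in \cite[Section 1.3]{DH2}. For the lattice equation at equilibrium, Lukkarinen and Spohn \cite{LS} had computed the time correlations in infinite volume for short kinetic times.

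\subsection{The thermodynamic regime}
We work with $L\ge\alpha^{-2}$, so that the box is at least as large as the distance a wave travels in one kinetic time. The main obstacle in this regime comes from density fluctuations of long wavelength. A fluctuation at wave number $|p|\lesssim\alpha^2$ acts coherently during the whole kinetic time, and each of its occurrences in the perturbation series costs a factor $|\alpha|^{-1}$. Such factors have to be removed by cancellations. Dimension two is the hardest, because small wave numbers are least rare there.

To let $L$ be exponentially large we must also approximate the solution with an exponentially small error. We therefore control the series up to an order which is a power of $1/|\alpha|$.

\subsection{Organization of the paper}
Section~\ref{results} states the two main theorems. Section~\ref{tools} collects estimates on lattice sums. In Section~\ref{dress} we sum the leading diagrams, and in Section~\ref{skel} we bound all the others. Section~\ref{approx} returns from the series to the true solution.

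\subsection{Notations}
Throughout, $T=\alpha^{-2}\le L$ and $I=[0,\tau_*T]$, with $\tau_*$ fixed. We set
\[
\kappa=\tfrac1{1000d},\qquad\lambda_0=\tfrac12-\kappa,\qquad\rho_0=T^{-\lambda_0},\qquad N=\lfloor T^{\epsilon}\rfloor ,
\]
where $\epsilon=\epsilon(d)>0$ is small. Constants may depend on $d$, $\tau_*$ and the solution of \eqref{KZ}, except that exponents of $N$ depend only on $d$. We write $x\approx y$ if $|x-y|\lesssim1/T$. A \emph{unit ball} is a ball of radius $O(1)$ with arbitrary center.

We denote by $\int_L f(k)\,dk$ the sum $L^{-d}\sum_{k\in\Z^d_L}f(k)$, and sets of lattice points are measured accordingly. The function $\chi$ is smooth and radial, takes values in $[0,1]$, equals $1$ for $|k|\le\frac12$ and vanishes for $|k|\ge1$. The functions $\psi_\xi=\psi(\cdot-\xi)$, $\xi\in\Z^d$, form a smooth compactly supported partition of unity.

The Wiener algebra $\W$ consists of the Fourier transforms of finite measures. Its norm does not increase under composition with affine maps. We set
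\[
\|f\|_X=\sum_\xi\big(\|\psi_\xi f\|_\W+\|\psi_\xi\nabla f\|_\W\big),\qquad
\|f\|_Y=\sup_\xi\big(\|\psi_\xi f\|_\W+\|\psi_\xi\nabla f\|_\W\big).
\]
Then $Y$ is an algebra, and $X$ is an ideal in it which contains the Schwartz class $\mathscr S$.

\section{Statement of the results}\label{results}

\subsection{Formal derivation of (KZ)}
Multiply the right-hand side of \eqref{modes} by a parameter $z$, and expand the solution as a formal series
\begin{equation}\label{series}
a_k(t;z)=\sum_{l\ge0}z^lJ_l(t,k).
\end{equation}
We compare two solutions with the same datum and with parameters $z_1,z_2\in[0,1]$. Define
\[
Q_s(f_1,f_2,f_3)(k)=2\iint e^{2isp\cdot q}f_1(k+p)f_2(k+p+q)f_3(k+q)\,dp\,dq,
\]
\[
\Gamma=\int_\R Q_s\,ds,\qquad\sigma^\pm[f]=\int_{\pm s>0}\big(Q_s(f,1,f)-2Q_s(1,f,f)\big)\,ds .
\]
The kernel of $\Gamma$ is $4\pi\delta(2p\cdot q)$. If one expands to second order in $\alpha$ and treats the fields as Gaussian, one finds that $\E\,a_k(t;z_i)\overline{a_k(t;z_j)}$ should be close to $n_{ij}(\alpha^2t,k)$, where
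\begin{equation}\label{limit}
\partial_\tau n_{ij}=\big(z_i^2\sigma^+[n_{ii}]+z_j^2\sigma^-[n_{jj}]\big)n_{ij}+z_iz_j\Gamma(n_{ij},n_{ji},n_{ij}),\qquad n_{ij}(0)=\nin .
\end{equation}
For $i=j$ this is \eqref{KZ}, and $n_{ii}(\tau)=n(z_i^2\tau)$. Lemma~\ref{replica} shows that the whole system is solvable for as long as \eqref{KZ} is.

\subsection{Uniform bounds and approximation theorem}
Fix a nonnegative solution $n\in C([0,\tau_*];\mathscr S(\R^d))$ of \eqref{KZ}. Neither $n$ nor $\tau_*$ is assumed to be small. The series \eqref{series} cannot then be expected to converge at $z=1$. Our first theorem replaces convergence by analytic continuation along $[0,1]$. It is stated for spectra $\phi$ near $\nin$, with $\fm=\int_L\phi$.

\begin{theorem}\label{cont}
There is $\delta>0$ such that the following holds for small $|\alpha|$, with $U=\{z\in\mathbb C:\operatorname{dist}(z,[0,1])<\delta\}$. Let $T\le L\le e^N$, and let the initial spectrum $\phi\ge0$ have compact support and satisfy $\|\phi-\nin\|_X<\delta$. For each $t\in I$ and $k\in\Z^d_L$ there is a holomorphic function $F$ on $U^2$ such that:
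\begin{itemize}
\item[(i)] $|F|\lesssim1$ on $U^2$;
\item[(ii)] for $l_1+l_2\le2N$, the coefficient of $z_1^{l_1}z_2^{l_2}$ in $F$ is $\E\,J_{l_1}(t,k)\overline{J_{l_2}(t,k)}$;
\item[(iii)] on $[0,1]^2$ we have $|F-n_{12}(\alpha^2t,k)|\lesssim T^{-\kappa/10}+\|\phi-\nin\|_X$.
\end{itemize}
\end{theorem}

Our main result is the following.

\begin{theorem}\label{main}
For each $d\ge2$ there is $c>0$ with the following property. Let $n\in C([0,\tau_*];\mathscr S(\R^d))$ be a nonnegative solution of \eqref{KZ} with $n(0)=\nin$, and let $A>0$. Suppose that $|\alpha|$ is small enough, depending on $n$, $\tau_*$ and $A$, and that
\[
\alpha^{-2}\le L\le\exp(|\alpha|^{-c}).
\]
Then the event $\mathcal E$ that \eqref{NLS} has a smooth solution on $[0,\tau_*\alpha^{-2}]$ has probability at least $1-L^{-A}$. For all $t$ in this interval and all $k\in\Z^d_L$,
\begin{gather}
\Big|\E\big(\one_{\mathcal E}|a_k(t)|^2\big)-n(\alpha^2t,k)\Big|\le|\alpha|^c,\label{main1}\\
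\Big|\E\big(\one_{\mathcal E}\,a_k(t)\overline{a_k(0)}\big)-\nin(k)\exp\int_0^{\alpha^2t}\sigma^+[n(\tau)](k)\,d\tau\Big|\le|\alpha|^c.\label{main2}
\end{gather}
\end{theorem}

Estimate \eqref{main2} gives the damping and the frequency shift of a single mode. It is a counterpart, out of equilibrium, of the theorem of \cite{LS}.

\begin{remark}
The theorem covers all scaling laws $|\alpha|=L^{-\gamma}$ with $0<\gamma\le\frac12$. It also reaches $\gamma=0$, in the sense that $|\alpha|=(\log L)^{-1/c}$ is allowed. To our knowledge, boxes larger than every power of $1/|\alpha|$ had not been treated in any dimension. Two cases are not covered: the smaller boxes $|\alpha|^{-1}\ll L\ll\alpha^{-2}$, and the literal limit $L\to\infty$ at fixed $\alpha$.
\end{remark}

\subsection{The method and its relation to earlier work}
We use the graphs that Deng and Hani call molecules. The role of two-vertex insertions and of ladders, the idea of cutting vertices with a small momentum transfer, and the principle that all remaining vertices yield a power gain come from \cite{DH1,DH2}. The cancellation (W) below is a version of the ones they found for irregular chains and vines. Integrating momenta vertex by vertex with the help of resolvents follows \cite{EY,LS}. Dressed propagators and skeleton diagrams are classical in physics \cite{Wyld}. A relation between the algorithm of \cite{DH1} and Kruskal's algorithm is described in \cite{BC}.

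The argument differs from these works in three places. First, long times are reached by a conformal change of the variable $z$, in place of the iteration in time of \cite{DH3}. This is a classical summation method, and the map we use is the one of Barvinok's interpolation method \cite{Bar}. Second, small momentum transfers are handled at all scales at once, by means of a minimal spanning tree and a count of sources and sinks which expresses causality. This count is what reaches $d=2$. Third, the linearized flow is controlled by differentiating the approximate solution with respect to the datum, so that no further diagrams are needed.

\section{Estimates on lattice sums}\label{tools}

For a real symmetric $m\times m$ matrix $S$ and $q\in(\R^d)^m$, write $S(q)=\sum S_{ij}\,q_i\cdot q_j$.

\begin{lemma}\label{gauss}
Let $R,S$ be real symmetric matrices with $R\ge1$ and $\|R\|+\|S\|\lesssim T$. For any $q^0$, any real linear function $\ell$ and any $F\in\W$,
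\[
\Big|\int_Le^{-R(q-q^0)+iS(q)+i\ell(q)}F(q)\,dq\Big|\le C^m|\det(R-iS)|^{-1}\|F\|_\W .
\]
If $F=F(k,q)$, the same bound holds for the $\W$ norm in $k$.
\end{lemma}

\begin{proof}
It suffices to treat a plane wave $F$. Let $M=R-iS$. Poisson's formula bounds the sum by
\[
C^m|\det M|^{-d/2}\sum_{j\in\Z^{dm}}\exp\big(-\tfrac14(\Re M^{-1})(y+2\pi Lj)\big)
\]
for some $y$. We have $\Re M^{-1}=M^{-1}R(M^{-1})^*\gtrsim T^{-2}$ and $L\ge T$, so the series is at most $C^m$. Finally $|\det M|\ge1$ and $d\ge2$.
\end{proof}

If $m$ is bounded and $F$ is supported in a unit ball, we may take $R=1$ and omit the Gaussian. We will also use that
\begin{equation}\label{mono}
R\ge cR'>0,\quad0<c\le1\qquad\Longrightarrow\qquad|\det(R-iS)|\ge c^m|\det(R'-iS)| .
\end{equation}
Indeed $|\det(R-iS)|$ increases with $R$, because $\Re(R-iS)^{-1}\ge0$, and the case $R=cR'$ follows by simultaneous diagonalization.

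\begin{lemma}\label{count}
Let $k,p,q$ range over the lattice points of given unit balls. The following bounds are uniform in all parameters.
\begin{itemize}
\item[(i)] The set $\{k:p'\cdot k\approx\beta\}$ has measure $\lesssim T^{-1}\big(1+\max(|p'|,T^{-1})^{-1}\big)$. The set $\{k:|k-k'|^2\approx\beta\}$ has measure $\lesssim T^{-1}$.
\item[(ii)] The set $\mathcal Q=\{(p,q):p\cdot q\approx\beta\}$ has measure $\lesssim T^{-1}$.
\item[(iii)] Let $\ell=ap+bq$ with bounded integers $(a,b)\ne0$. Let $|\omega|=1$ and $\rho\ge T^{-1}$. The part of $\mathcal Q$ where $|\omega\cdot\ell-\beta'|\le\rho$ has measure $\lesssim\rho T^{-1}\log T$. The integral over $\mathcal Q$ of $\max(|\ell-k'|,T^{-1})^{-1}$ is $\lesssim T^{-1}\log^2T$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), bound the measure by the volume of the $O(1/L)$-neighborhood of the set, and use $L\ge T$ and $d\ge2$. Part (ii) follows by summing in $q$ and then in $p$. The same order of summation gives the first bound in (iii) if $b=0$, since the part of the slab where $|p|\sim2^j$ has measure $\lesssim\rho2^{j(d-1)}$. The case $a=0$ is symmetric. If $ab\neq0$, write $4ab\,p\cdot q=|\ell|^2-|ap-bq|^2$ and sum in $ap-bq$ first. The second bound in (iii) follows from the first by dyadic decomposition.
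\end{proof}

\begin{lemma}\label{time}
Let $m\le2N$ and $L\le e^N$. Let $\mathcal D\subset I^m$ be defined by $O(m)$ inequalities, each comparing a coordinate with another coordinate or with a constant. Let $\Omega_1,\dots,\Omega_m$ be real functions on a finite measure space $\mathcal A$, each taking at most $L^C$ values. Then
\[
\int_{\mathcal A}\Big|\int_{\mathcal D}e^{i\sum t_v\Omega_v}\,dt\Big|\le N^{Cm}\,T^m\sup_\beta\operatorname{meas}\{\Omega_v\approx\beta_v\text{ for all }v\}.
\]
\end{lemma}

\begin{proof}
By ordering the coordinates and the constants, split $\mathcal D$ into at most $(Cm)!$ products of simplices $\{a<t_1<\dots<t_j<b\}$. Up to a phase, the integral over such a simplex is the value at $b-a$ of the convolution of the functions $\one_{s>0}e^{-is(\Omega_1+\dots+\Omega_i)}$, $0\le i\le j$. Insert the factor $e^{-s/T}$ and take Fourier transforms. This bounds the integral by
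\[
C\int_\R\prod_{i=0}^j\frac{T}{\la T(\omega+\Omega_1+\dots+\Omega_i)\ra}\,d\omega .
\]
Rounding each $\Omega_v$ to a point $\beta_v\in T^{-1}\Z$ changes this by a factor at most $(Cm)^j$. Now sum over $\beta_j,\dots,\beta_2$, each at the cost $CT\log L$. The remaining integral in $\omega$ and sum over $\beta_1$ cost $CT\log^2L$.
\end{proof}

\section{Diagrams and dressed propagators}\label{dress}

\subsection{Diagrams}
A \emph{diagram} $G$ is a connected directed multigraph with the following structure. It has a \emph{root}, with one incoming and one outgoing half-edge. Each of its other $|G|$ vertices has two numbered incoming and two numbered outgoing half-edges. One of these four is its \emph{parent} half-edge, and following parents from any vertex leads to the root. A vertex has \emph{color} $1$ or $2$ according as this path ends at the incoming or at the outgoing half-edge of the root. Edges containing a parent half-edge are \emph{tree edges}, and the others are \emph{correlation edges}.

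Edges carry momenta, which are conserved at the vertices, and vertices carry times in $I$. The root has time $t$ and momentum $k$. If $v$ has incoming momenta $k_1,k_3$ and outgoing momenta $k_2,k_4$, its \emph{gaps} are $p_v=k_1-k_4$ and $q_v=k_3-k_4$, and
\[
\Omega_v=|k_2|^2+|k_4|^2-|k_1|^2-|k_3|^2=2p_v\cdot q_v .
\]
The value of $G$ is the integral, over the times and the $|G|$ free momenta, of the product of the following factors.
\begin{itemize}
\item A vertex of color $j$ gives $\mp\frac i2\alpha z_je^{it_v\Omega_v}$, with the minus sign if its parent half-edge is outgoing.
\item A tree edge gives the indicator that the child is earlier than the parent.
\item A correlation edge $e$ gives $\phi(k_e)$.
\end{itemize}

To \emph{split} a vertex is to pair each incoming half-edge with an outgoing one, which produces two \emph{half-vertices}. There are two splittings. The momentum jumps at the half-vertices by $\pm p_v$ for one of them, and by $\pm q_v$ for the other. A gap vanishes on all flows of a connected graph exactly when the corresponding splitting disconnects the graph. In that case $v$ is a \emph{cut vertex}. An Euler circuit shows that at most one of the two splittings disconnects.

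\begin{lemma}\label{tadpole}
As a formal series, $\sum z_1^{l_1}z_2^{l_2}\,\E J_{l_1}\overline{J_{l_2}}$ is the sum of the values of the diagrams without cut vertices.
\end{lemma}

\begin{proof}
Iterate Duhamel's formula and apply Wick's theorem. This gives the sum over all diagrams, with additional bivalent vertices for the term $-2\fm a_k$. The factor $\frac12$ compensates for the two possible numbers of the parent half-edge.

At a cut vertex, the side which does not contain the root hangs from two half-edges, neither of which is the parent. Deleting all such sides leaves a diagram without cut vertices, with bivalent insertion points on its edges. Fix this diagram, together with the insertion points, their parents and their times. The sum over everything that can occupy one insertion point, at time $s$ and of color $j$, is
\[
\mp i\alpha z_j\Big(2\int_L\E|a_{k'}(s;z_j)|^2\,dk'-2\fm\Big).
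\]
This formal series vanishes by conservation of mass.
\end{proof}

Let $h(p,q)=(1-\chi(p/\rho_0))(1-\chi(q/\rho_0))$, and insert $1=h+(1-h)$ at every vertex. Vertices carrying $h$ are \emph{hard} and the others are \emph{soft}. Both factors have $\W$ norm $O(1)$.

A \emph{piece} is a set of two or three hard vertices joined to the rest of the diagram by exactly two edges. Since there is no cut vertex, joining these two edges to each other turns a piece into a quadruple edge or into a triangle with doubled sides. Nonempty proper subsets of a piece have at least four boundary edges. By submodularity of the number of boundary edges, distinct pieces are therefore disjoint.

Replace pieces by edges until none is left. The result does not depend on the order, and is called a \emph{skeleton}. Conversely, inserting a piece never creates a cut vertex. Thus the sum in Lemma~\ref{tadpole} is a sum over skeletons in which each edge stands for all the ways of inserting pieces on it.

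Kernels will be written as functions of the time at the head, the time at the tail, and the momentum. Let $\circ$ denote composition in time, and let $\theta^\pm(t,s)=\one_{\pm(t-s)>0}$. A skeleton edge carries $\sR^+_i$ if it is the parent edge of its tail, and $\sR^-_j$ if it is the parent edge of its head. Otherwise it carries $\sC_{ij}$. Here $i$ and $j$ are the colors at the head and at the tail. Decomposing according to the chain of outermost pieces gives
\begin{equation}\label{dyson}
\begin{gathered}
\sR^+_i=\theta^++\theta^+\circ\Sigma^+_i\circ\sR^+_i,\qquad\sR^-_j=\theta^-+\sR^-_j\circ\Sigma^-_j\circ\theta^-,\\
\sC_{ij}(t,s)=\sR^+_i(t,0)\,\phi\,\sR^-_j(0,s)+(\sR^+_i\circ\Sigma^0_{ij}\circ\sR^-_j)(t,s).
\end{gathered}
\end{equation}
The kernels $\Sigma$ are finite sums over pieces whose internal edges carry $\sR^\pm$ and $\sC$. Of the two external half-edges, only the outgoing one is a parent in $\Sigma^+$, only the incoming one in $\Sigma^-$, and both in $\Sigma^0$. We use \eqref{dyson} for all $k\in\R^d$, with internal momenta in $k+\Z^d_L$.

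Let $Q^L_s$ be $Q_s$ with the integral replaced by the lattice sum and with the factor $h^2$ inserted. The two-vertex parts of the kernels are
\begin{equation}\label{sunset}
\begin{aligned}
\Sigma^0_{ij}(t,s):&\quad\alpha^2z_iz_j\,Q^L_{t-s}(\sC_{ij},\sC_{ji},\sC_{ij}),\\
\Sigma^\pm_i(t,s):&\quad\alpha^2z_i^2\big(Q^L_{t-s}(\sC_{ii},\sR^\mp_i,\sC_{ii})-2Q^L_{t-s}(\sR^\pm_i,\sC_{ii},\sC_{ii})\big).
\end{aligned}
\end{equation}
The first and third arguments are taken at $(t,s)$, and the second at $(s,t)$.

\subsection{Decay of the pieces}

\begin{lemma}\label{piece}
Let the internal edges of a piece $P$ carry time-independent functions $f_e$, supported in unit balls, with $\|f_e\|_\W\le1$. Let $D$ be the diameter of the set of times of $P$. The sum over the internal momenta of $\prod f_e\prod h(p_v,q_v)e^{it_v\Omega_v}$ has $\W$ norm in $k$ at most $w$. Here $w$ is a function of the time differences, depending on the $f_e$, and
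\begin{equation}\label{w}
w\lesssim\la D\ra^{-2},\qquad|\alpha|^{|P|}\int_{D\lesssim T}w\,D\lesssim T^{-1}\log T .
\end{equation}
\end{lemma}

\begin{proof}
We use differences of momenta as variables, so that the phase does not depend on $k$. For two vertices the phase is $\pm2D\,p\cdot q$, and Lemma~\ref{gauss} gives the result.

For three vertices, the two edges of a side of the triangle are either parallel on all sides or opposite on all sides. In the first case, let $2x_j$ be the difference of the two momenta going from vertex $j$ to vertex $j+1$. The phase is $2\sum(t_j-t_{j+1})|x_j|^2$. Lemma~\ref{gauss} gives $w=C\prod\la t_j-t_{j+1}\ra^{-1}$, and $\int wD\lesssim\log^2T$.

In the second case the three vertices have a common gap $p$, and their other gaps $q_j$ add up to zero. The phase is $2p\cdot(s_1q_1+s_2q_2)$ with $s_j=t_j-t_3$. Lemma~\ref{gauss} gives the bound $\la D\ra^{-2}$. For the second bound, keep one factor $1-\chi(p/\rho_0)$ and smooth cutoffs of $p,q_1,q_2$ to unit balls. Expand the rest of the amplitude in plane waves, and sum in $q_1$ and $q_2$. This gives an average over $(y_1,y_2)$, with respect to a measure of mass $O(1)$ independent of the times, of
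\begin{equation}\label{Psi}
\int_L\one_{|p|\ge\rho_0/2}\,\Psi(2s_1p+y_1)\,\Psi(2s_2p+y_2)\,dp,\qquad\Psi(x)=\prod_{i=1}^d\la\operatorname{dist}(x^i,2\pi L\Z)\ra^{-2},
\end{equation}
where $p$ stays in a unit ball. By symmetry assume $|s_2|\le|s_1|$, so that $D\lesssim|s_1|$. The integral in $s_2$ is $\lesssim|p|^{-1}+T/L\lesssim\rho_0^{-1}$. The sum in $p$ then gives $\la s_1\ra^{-d}$. Hence $\int wD\lesssim\rho_0^{-1}\log T$, and $|\alpha|^3\rho_0^{-1}\le T^{-1}$.
\end{proof}

\subsection{The limit system}

\begin{lemma}\label{replica}
For $z_1,z_2\in[0,1]$, system \eqref{limit} has a solution on $[0,\tau_*]$ with $n_{ii}(\tau)=n(z_i^2\tau)$ and $n_{21}=\overline{n_{12}}$. It is bounded in $\mathscr S$, uniformly in $z_1,z_2$.
\end{lemma}

\begin{proof}
Let $f=\la k\ra^{-M}$ with $M>d$. We claim that $\Gamma(f,f,f)\lesssim f$. On the resonant set $|k+p|^2+|k+q|^2\ge|k|^2$, so by symmetry we may assume $f(k+q)\lesssim f(k)$. The remaining integral is $\int f(k+p)|p|^{-1}\int_{q\perp p}f(k+p+q)\,dq\,dp\lesssim1$.

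Since $Q_s$ commutes with translations and decays like $\la s\ra^{-2}$, all $k$-derivatives of $r_i(\tau,s)=\exp\int_s^\tau z_i^2\sigma^+[n_{ii}]$ are bounded. The system reads
\[
n_{ij}(\tau)=(r_i\overline{r_j})(\tau,0)\,\nin+z_iz_j\int_0^\tau(r_i\overline{r_j})(\tau,s)\,\Gamma(n_{ij},\overline{n_{ij}},n_{ij})(s)\,ds .
\]
By the Cauchy--Schwarz inequality and the equations for $i=j$, the right-hand side preserves the condition $|n_{12}|\le(n_{11}n_{22})^{1/2}$. Picard iteration in this set converges on all of $[0,\tau_*]$, and gives a rapidly decaying solution. Its derivatives in $k$ solve linear equations, which the claim controls by induction on the order.
\end{proof}

\subsection{The dressed propagators}
Write $\sN_{ij}(t)=\sC_{ij}(t,t)$.

\begin{proposition}\label{prop}
If $\delta$ and $|\alpha|$ are small, system \eqref{dyson} has a solution on $I^2$, holomorphic in $(z_1,z_2)\in U^2$, with
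\[
\|\sR^\pm\|_Y+\|\sC\|_X+T\|\partial_t\sN\|_X\lesssim1,\qquad\iint_{I^2}\big(\|\Sigma^\pm\|_Y+\|\Sigma^0\|_X\big)\lesssim1 .
\]
On $[0,1]^2$ we have $\|\sN_{ij}(t)-n_{ij}(\alpha^2t)\|_X\lesssim T^{-1/3}+\|\phi-\nin\|_X$.
\end{proposition}

\begin{proof}
Suppose that $\|\sR^\pm\|_Y,\|\sC\|_X\le B$ on $[0,t_1]^2$. Decompose each edge of a piece with the $\psi_\xi$. Once $k$ and the correlation edges are localized, conservation of momentum leaves $O(1)$ choices for the tree edges. For $\Sigma^0$ the correlation edges also localize $k$. A derivative in $k$ falls only on the propagators. By the first bound in \eqref{w}, the two-vertex and three-vertex parts of $\Sigma$ are therefore
\[
O_B\big(\alpha^2\la t-s\ra^{-2}\big)\qquad\text{and}\qquad O_B\big(|\alpha|^3\la t-s\ra^{-1}\big),
\]
in $Y$ for $\Sigma^\pm$ and in $X$ for $\Sigma^0$.

The values of the right-hand sides of \eqref{dyson} on $[0,t_1]^2$ involve only times in $[0,t_1]$. So \eqref{dyson} is a Volterra system with bounded polynomial nonlinearity. It has a unique local solution, holomorphic in $z$, which can be continued while it stays bounded. It suffices to improve $B$ to a constant independent of $B$.

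By \eqref{dyson}, both $\sC(t,s)-\sN(t)$ and $\sR^\pm-\theta^\pm$ are $O_B(\alpha^2|t-s|)$. Also
\[
\partial_t\sN(t)=\big(\Sigma^+\circ\sC+\sC\circ\Sigma^-+\Sigma^0\circ\sR^-+\sR^+\circ\Sigma^0\big)(t,t).
\]
Inserting \eqref{sunset} we obtain
\[
\partial_t\sN=\alpha^2\mathcal K^t(z,\sN)+O_B(|\alpha|^3\log T).
\]
Here $\mathcal K^t$ is the right-hand side of \eqref{limit} with $Q_s$ replaced by $\one_{|s|\le t}Q^L_s$. It is a cubic polynomial on $X^4$ whose bounds do not depend on $B$.

Let $n_{ij}$ be the solution of Lemma~\ref{replica} at the point $z'\in[0,1]^2$ nearest to $z$. On these Schwartz functions, replacing $Q_s$ by $Q^L_s$ makes an error $\lesssim\min(\la s\ra^{-2},\rho_0^2+\la s\ra/L)$ in $X$. Its integral in $s$ is $\lesssim T^{-1/3}$. The restriction $|s|\le t$ makes an error $O(\la t\ra^{-1})$. Gronwall's inequality gives
\[
\|\sN_{ij}(t)-n_{ij}(\alpha^2t)\|_X\le C\big(|z-z'|+\|\phi-\nin\|_X+T^{-1/3}\big)+O_B(|\alpha|\log T)\le1 ,
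\]
with $C$ independent of $B$. Thus $\sN$ is bounded independently of $B$. The same substitutions give
\[
\|\partial_t\sR^+(t,s)\|_Y\le C\alpha^2\|\sR^+(t,s)\|_Y+O_B(|\alpha|^3\log T),\qquad\iint\|\Sigma^0\|_X\le C+O_B(|\alpha|\log T).
\]
These bound $\sR^+$, and likewise $\sR^-$. The last equation of \eqref{dyson} then bounds $\sC$.
\end{proof}

An \emph{elementary kernel} at $\xi$ is a function $f(k)\one_J(t)\one_{J'}(s)$, where $J,J'$ are intervals, $\|f\|_\W\le1$ and $\operatorname{supp}f\subset\operatorname{supp}\psi_\xi$. A kernel has \emph{masses} $(b_\xi)$ if, for each $\xi$, its product with $\psi_\xi$ is an integral of elementary kernels against a measure of mass $b_\xi$.

\begin{lemma}\label{struct}
\begin{itemize}
\item[(i)] The kernel $\sC$ has masses with $\sum b_\xi\lesssim1$. The kernel $\sR^\pm$ is $\theta^\pm$ times a kernel with $\sup b_\xi\lesssim1$.
\item[(ii)] For $t>s$,
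\[
\sC(t,s)=\sR^+(t,s)\sN(s)+\sE(t,s),\qquad\sC(s,t)=\sN(s)\sR^-(s,t)+\sE(s,t).
\]
For each fixed $s$ the errors, as functions of $(t,k)$, have masses with $\sum b_\xi\lesssim T^{-1}\log T$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\sR^\pm=\theta^\pm+\theta^\pm\circ(\Sigma^\pm+\Sigma^\pm\circ\sR^\pm\circ\Sigma^\pm)\circ\theta^\pm$, and the kernel in parentheses is bounded in $L^1(I^2;Y)$. This proves (i) for $\sR^\pm$, and \eqref{dyson} then gives it for $\sC$.

Solving the equation $\partial_t\sC=\Sigma^+\circ\sC+\Sigma^0\circ\sR^-$ from $t=s$, we find
\[
\sE(t,s)=\iint_{t_2<s<t_1}\sR^+(t,t_1)\big(\Sigma^+(t_1,t_2)\sC(t_2,s)+\Sigma^0(t_1,t_2)\sR^-(t_2,s)\big)\,dt_1\,dt_2 .
\]
Insert (i) for every propagator. When the time differences in the piece are fixed, the condition $t_2<s<t_1$ confines the remaining time to an interval of length at most $D$. The second bound in \eqref{w} concludes. The other error is symmetric.
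\end{proof}

\section{Proof of Theorem~\ref{cont}: bounds on the skeletons}\label{skel}

Let $F$ be the sum of the values of all skeletons with at most $2N$ vertices, computed with the propagators of Proposition~\ref{prop}. It satisfies (ii) by Section~\ref{dress}. The skeleton without vertices contributes $\sN_{12}(t,k)$. The theorem will follow once we show that the other skeletons contribute $O(T^{-\kappa/10})$ in total, uniformly on $U^2$.

\subsection{Sources and sinks}
Fix a skeleton with at least one vertex. With $\chi_p=\chi(p/\rho_0)$, write at each soft vertex
\[
1-h=\chi_p(1-\tfrac12\chi_q)+\chi_q(1-\tfrac12\chi_p).
\]
Choose one of the two terms, and split the vertex along the gap which is small in that term. Then split every cut vertex of the resulting graph along its disconnecting gap. This second operation does not change the space of flows, so it leaves no cut vertex.

Let $\cS$ be the set of all split vertices, and call $p_v$ the gap along which $v\in\cS$ is split. For a hard vertex of $\cS$ this gap is a signed sum of gaps of soft vertices. So $|p_v|\le2N\rho_0$ for all $v\in\cS$. By a sharp dyadic decomposition into $O(\log T)$ cases for each $v\in\cS$, we may assume that
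\[
\lambda_0\le\lambda_v\le1,\qquad|p_v|\lesssim NT^{-\lambda_v},\qquad|p_v|\gtrsim T^{-\lambda_v}\ \text{ unless }\lambda_v=1 .
\]

The half of $v\in\cS$ which contains the parent half-edge is its \emph{sink}. The other half is its \emph{source}. A \emph{configuration} consists of the graph with the choices above, the colors, the sinks, and the choice of the later end of each edge. Within a configuration we sum over the parents. They are chosen independently at each vertex, among the half-edges leading to a later end of the same color.

The split graph falls into \emph{components}. We regard a component $K$ as a $4$-regular graph on its unsplit vertices, or as a circle if it has none. Its edges are called \emph{lines}. Sources, sinks and the root are \emph{marks} on the lines. All vertices of $K$ are hard and none is a cut vertex; in particular no line joins a vertex to itself.

Let $H$ be the multigraph whose nodes are the components and whose edges are the elements of $\cS$. It is connected, and it has no bridge because the skeleton has no cut vertex. A chain of parents can leave a component only through a source. We record two consequences.
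\begin{itemize}
\item Every nonempty union of components not containing the root has an \emph{exit}, that is, a source whose sink lies outside the union.
\item If a component without the root has exactly one exit, then all its other vertices and marks are earlier than the exit and have its color.
\end{itemize}
In each component we fix a \emph{reference line}: the line of the root if there is one, and otherwise a line carrying an exit. We also fix a spanning tree $\cT$ of $H$ which minimizes $\sum_{v\in\cT}\lambda_v$.

\subsection{Elimination of a component}
Delete the reference line of $K$, and then all bridges. The connected parts that remain are called \emph{blocks}. The \emph{deficiency} of a block $B$ is $\partial B=\sum_{v\in B}(4-\deg_Bv)$. As $K$ has no bridge, the initial blocks have deficiency $2$ and contain all vertices.

A \emph{step} on a block $B$ deletes a vertex $v$ of degree $2$ or $3$, and then all bridges and isolated vertices. The blocks that remain are the \emph{children} of $B$. Since $B$ has no bridge, $B-v$ is connected. After the children are contracted to points, $B$ becomes a cycle through $v$ if $\deg v=2$. If $\deg v=3$, it becomes a union of three paths from $v$ to a common \emph{center}. In both cases each child loses at most three ends of lines.

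We choose a vertex of degree $2$ whenever there is one. If there is none, only the center can become isolated. When the center is a vertex $v'$ and there is no child, $B$ is a triple line. When it is a vertex $v'$ and there is exactly one child, $v$ and $v'$ are joined by a double line, and each is joined to the child by one line, called a \emph{rail}. Such a step is a \emph{rung}. It is \emph{parallel} or \emph{antiparallel} according to the directions of the two rails.

We take a rung only if every vertex of degree $3$ in $B$ gives one. These vertices are then matched in pairs by double lines. If the preceding step was also a rung, its rails end at the only two new vertices of degree $3$. These must be matched with each other, and we take that pair. Otherwise we take a pair with an unmarked double line, if there is one. Consecutive rungs thus form a ladder, and they are all parallel or all antiparallel.

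A step is \emph{good} if it has degree $2$, or if it is a parallel rung with unmarked double line. Let $\nu_K$ be the number of good steps, and $\mu_K$ the number of marks.

From each maximal ladder of antiparallel rungs, discard the first rung and every rung touching a marked line. The maximal sequences of at least two consecutive rungs that remain are the \emph{runs}.

Finally, a \emph{piece of $K$} is a block with two or three vertices and deficiency $2$. Some line of it must be marked, since a skeleton contains no piece.

\begin{lemma}\label{comb}
\begin{itemize}
\item[(i)] The number of runs and the number of vertices outside the runs are $\lesssim\nu_K+\mu_K$.
\item[(ii)] If $\nu_K=0$, every block without children is a piece with two vertices.
\item[(iii)] Suppose that $\nu_K=1$, that $K$ has no piece, and that at most one line other than the reference line is marked. Then there is a block $B$ with $\partial B=2$ for which one of the following holds. Either $B$ is the complete graph on five vertices minus a line; or the step on $B$ has degree $3$, removes a single vertex, and is followed by an antiparallel rung with unmarked double line.
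\end{itemize}
\end{lemma}

\begin{proof}
A block without children is a triple line or undergoes a step of degree $2$. This proves (ii), and shows that there are at most $\nu_K+\mu_K$ such blocks. The same bound follows for the steps with two or more children.

The cycle space of the initial blocks has dimension $|K|$, and a step lowers it by $\deg v-1$. Hence the number of vertices which become isolated equals the number of steps of degree $3$. So the number of steps whose center is a child equals the number of vertices isolated in steps of degree $2$. Such vertices have degree $2$. A block contains at most three vertices which have degree $2$ for the first time, and it then undergoes a good step. So this number is at most $3\nu_K$.

All other steps of degree $3$ are rungs. At most $\nu_K+\mu_K$ of them are parallel, and every maximal ladder is followed by a step which is not a rung. This proves (i).

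In (iii), the good step must have degree $2$, and there is only one block without children. The blocks form a chain $B_0\supset\dots\supset B_f$, and $B_f$ is a cycle with $j\ge2$ vertices. Each earlier step is a rung, which preserves the deficiency, or removes a single vertex, which raises it by $2$. The block $B_{f-1}$ has no vertex of degree $2$, so $j\le3$. If $j=3$, then $B_{f-1}$ is the complete graph on four vertices. In either case all blocks before $B_f$ have deficiency at most $4$.

Let $B=B_i$ be the last block of deficiency $2$. Since it is not a piece, $i+1<f$. If the step on $B_{i+1}$ is not a rung, it leads to deficiency $6$. Then $B_{i+1}$ is complete on four vertices, which is the first alternative. If it is a rung, $B_{i+1}$ has two matched pairs, and we chose one with an unmarked double line. This rung is not good, so it is antiparallel.
\end{proof}

Let $r=|\cS|+\sum_K\nu_K$. If $\cS$ is empty, (ii) shows that $\nu_K\ge1$; so $r\ge1$. By (i), the skeleton has $O(r)$ runs and $O(r)$ vertices outside them. From now on $x\lessapprox y$ means $x\le N^{Cr}y$.

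\subsection{Counting in a component}
Fix the jumps at the marks of $K$ and the momentum at one point of the reference line. Disregard the vertices and the internal lines of the runs, and possibly those of one piece. Let $m$ be the number of remaining vertices. Consider the set $\mathcal A$ of the remaining momenta which lie in prescribed unit balls and satisfy, at each remaining vertex,
\[
\Omega_v\approx\beta_v,\qquad|p_v|,|q_v|\ge\rho_0/2 .
\]

\begin{lemma}\label{vol}
We have $\operatorname{meas}\mathcal A\lessapprox T^{-m/2-e}$ with $e=0$. If no piece is disregarded, then moreover:
\begin{itemize}
\item[(i)] if $\nu_K\ge1$, we may take $e=\frac12+\kappa(\nu_K-1)$;
\item[(ii)] in the situation of Lemma~\ref{comb}(iii), we may take $e=1$;
\item[(iii)] let $\nu_K=0$, and let $\ell$ be the difference of the momenta at two marks. If $\ell$ is not constant, confining it to a slab of width $\rho\ge T^{-1}$ gives an extra factor $\rho$.
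\end{itemize}
\end{lemma}

\begin{proof}
We reveal the momenta in the order of the steps. The momentum of a bridge is determined by those revealed before.

A step of degree $3$ reveals $(p_v,q_v)$, and costs $T^{-1}$ by Lemma~\ref{count}(ii). A step of degree $2$ reveals one vector $k'$. Then $\Omega_v$ has the form $\pm2|k'-k''|^2+\beta$ or $\pm2p'\cdot k'+\beta$, where $k''$ and $\beta$ are known and $p'$ is a known gap of $v$. The cost is $T^{-1}$ or $T^{-1}(1+|p'|^{-1})$, and so at most $CT^{-1/2-\kappa}$. A run is treated as a single step. It reveals the momentum of one of its last rails, and costs $O(1)$. The steps outside the runs reveal $m$ vectors in all. This gives $e=0$, with a surplus $\kappa$ for each step of degree $2$.

At a good rung with vertices $v,v'$, the condition on $\Omega_v+\Omega_{v'}$ confines the momentum of a rail to a spherical shell, at the cost $T^{-1}$. The condition on $\Omega_v$ then costs $T^{-1/2-\kappa}$ as above. The surplus is $\frac12+\kappa$, which proves (i) if there is a good rung.

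Let $\ell$ be a nonconstant difference of two momenta. There is a step at which it becomes known. There it is a known vector plus a nonzero combination, with bounded integer coefficients, of the vectors being revealed. Suppose that this step has degree $3$ or is a run. By Lemma~\ref{count}(iii), a slab of width $\rho$ then gains a factor $\rho$, and the weight $\max(|\ell|,T^{-1})^{-1}$ can be \emph{absorbed}, both at the cost of logarithms. This proves (iii).

Apply this to the gap $p'$ at the first step of degree $2$. It is not constant, since $K$ has no cut vertex. After absorbing $|p'|^{-1}$, this step has surplus $\frac12$. This proves (i).

We turn to (ii). In the second alternative of Lemma~\ref{comb}(iii), let $v$ be the vertex removed from $B$, and let $x,x'$ be the vertices of the following rung. If $k'$ is the momentum of one of its rails, $\Omega_x+\Omega_{x'}$ is $\pm2p'\cdot k'$ plus a known number. Here $p'$ is the difference of the momenta on the two lines already deleted at $x$ and $x'$. These have opposite directions, so $p'$ is a gap of $v$ up to sign and up to a vector known earlier. By Lemma~\ref{count}(iii), the rung gains an extra factor $T^{-1}(1+\max(|p'|,T^{-1})^{-1})$. The weight is absorbed at $v$, and so $e=1$.

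In the first alternative we treat the five vertices of $B$ together. Restore the missing line. The complete graph on five vertices has only one Eulerian orientation up to isomorphism, and it has the Euler circuit $1,0,2,1,3,2,4,3,0,4$. Take as variables the jumps $p_j$ of the momentum at the first visit of $j\in\Z/5\Z$. The other gap at $j$ is $\pm p_{j-1}\pm p_{j+1}$, and the quadratic parts of the $\Omega_j$ add up to zero. So the quadratic part of $\sum s_j\Omega_j$ is
\[
S(p)=2\sum_j\pm(s_j-s_{j+1})\,p_j\cdot p_{j+1},\qquad|\det S|=2\prod_j|s_j-s_{j+1}| .
\]
Majorize each condition $\Omega_j\approx\beta_j$ by a nonnegative function of $T(\Omega_j-\beta_j)$ with compactly supported Fourier transform. Since $|\det(1-iS)|\ge|\det S|^{3/4}$, Lemma~\ref{gauss} bounds the measure by
\[
CT^{-5}\int_{|s|\lesssim T}\prod_j|s_j-s_{j+1}|^{-3/4}\,ds\lesssim T^{-15/4}.
\]
The integral converges by H\"older's inequality, applied to the five products which omit one factor. Finally $\frac{15}4-\frac52>1$.
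\end{proof}

\subsection{The estimate for one configuration}
We claim that the value of a configuration is
\begin{equation}\label{basic}
\lessapprox T^{-g}\prod_{\text{runs}}\frac{C^{m}}{m!},\qquad
g=\sum_{v\in\cS\setminus\cT}\big(2\lambda_v-\tfrac12\big)+\sum_{v\in\cT}\big(\tfrac12-\lambda_v\big)+\sum_Ke_K .
\end{equation}
Here $m$ is the number of rungs of the run, and $e_K$ is any exponent allowed by Lemma~\ref{vol} or by Step 4 below.

\step{Step 1: separation of variables.}
Insert Lemma~\ref{struct}(i) on every edge. Once the correlation edges are localized, there are $C^{|G|}$ choices for the tree edges. So, at the cost $C^{|G|}$, each edge carries a time-independent function of $\W$ norm at most $1$, supported in a unit ball, and $O(1)$ inequalities on the times of its ends.

\step{Step 2: the runs.}
Consider a run with rungs $(v_j,v_j')$, $1\le j\le m$. Fix its times and the momenta of its four external lines, and let $s_j=t_{v_j}-t_{v'_j}$. We sum over its $2m-1$ internal momenta by Lemma~\ref{gauss}. As coordinates we take the momentum of one line in each double line and in each internal pair of rails. We let $R$ be the sum of the squares of the momenta of all internal lines. The Gaussian, centered at a point of the support, is compensated in the edge factors at the cost $C^m$.

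To compute the determinant, keep only the linear parts of the momenta. The two rails leaving rung $j$ then carry the same vector $x_j$, and $x_0=x_m=0$. The quadratic part of the phase is $S=2\sum s_j\,p_j\cdot q_j$, where $p_j,q_j$ are the gaps of $v_j$. Also $R\gtrsim\sum(|p_j|^2+|q_j|^2)$.

If the condition $x_m=0$ is dropped, the $(p_j,q_j)$ are unimodular coordinates. In them $x_m$ is a linear form $\ell$ with coefficients in $\{0,\pm1\}$, whose part $\ell_j$ in $(p_j,q_j)$ is nonzero for every $j$. By Cramer's rule, the determinant of $1-iS$ on the kernel of $\ell$ has modulus
\[
|\det(1-iS)|\;|\ell^{\mathsf T}(1-iS)^{-1}\ell|\ \ge\ \prod_j\la s_j\ra^2\sum_j\frac{|\ell_j|^2}{\la s_j\ra^2}\ \ge\ \la s_1\ra\la s_2\ra\prod_{j\ge3}\la s_j\ra^2 .
\]
By \eqref{mono}, the sum over the internal momenta is at most $C^m$ times the inverse of the right-hand side.

The later vertex of an interior rung has its parent in an adjacent rung. Hence the sequence $\max(t_{v_j},t_{v'_j})$ has no interior local maximum. This allows only $2^{m-1}$ of its $m!$ orderings. With the factor $\alpha^{2m}$, the integral of our bound over the times of the run is therefore at most $C^m\log^2T/m!$.

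\step{Step 3: the other vertices.}
Keep the times of the runs fixed, and apply Lemma~\ref{time} to the $O(r)$ other times. Each of these vertices gives a factor $|\alpha|T=T^{1/2}$ and a condition $\Omega_v\approx\beta_v$.

The remaining momenta are determined by three groups of variables: the gaps $p_v$ for $v\in\cS\setminus\cT$; the momenta in each component relative to its reference line; and the reference momenta $k_K$ of the components without the root.

We sum first over the $k_K$, from the leaves of $\cT$ inwards. If $v\in\cT$ joins $K$ to its neighbor on the side of the root, then $\Omega_v=\pm2p_v\cdot k_K+\dots$. The condition on $\Omega_v$ gives a factor $T^{\lambda_v-1}$. The conditions at the vertices of $K$ do not involve $k_K$, and Lemma~\ref{vol} handles the second group. Finally each $p_v$ with $v\notin\cT$ gives $\lessapprox T^{-d\lambda_v}\le T^{-2\lambda_v}$. This proves \eqref{basic}.

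\step{Step 4: two further gains.}
Call a sink \emph{minimal} if it is earlier than its two neighbors along its line. A sink has a later neighbor, namely its parent. So the time of a sink which is not minimal lies between the times of its neighbors.

Each of the following operations modifies only the edges of one component and the use of the times of its sinks. They can therefore be applied independently in different components.

\smallskip
\noindent(W) \emph{If $K$ does not contain the root, has exactly one exit, and has a minimal sink $y$, we may take $e_K=\lambda_y$.}

Let $k_1$ be the momentum of the edge entering $y$ and $t_1$ the time of its other end. Define $k_2,t_2$ in the same way for the edge leaving $y$, and let $s=t_y$. The colors agree, so both edges are admissible parents. The two choices come with opposite signs, and together they give
\[
\sR^+(t_2,s,k_2)\,\sC(s,t_1,k_1)-\sC(t_2,s,k_2)\,\sR^-(s,t_1,k_1).
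\]
By Lemma~\ref{struct}(ii), this equals
\[
\sR^+(t_2,s,k_2)\,\sR^-(s,t_1,k_1)\,\big(\sN(s,k_1)-\sN(s,k_2)\big)
\]
plus two terms containing $\sE$. Write $\sN(s)=\phi+\int_0^s\partial_t\sN$. Since $\int_I\|\partial_t\sN\|_X\lesssim1$ and $|k_1-k_2|=|p_y|$, Steps 1--3 apply to the first term with an extra factor $|p_y|$. Only the supremum norm is used on these two edges.

In the terms containing $\sE$ we keep $t_y$ fixed in Step 3. We gain $T^{-1}\log T$ and give up the condition on $\Omega_y$, which was worth at most $T^{\lambda_y-1}$. The net gain is again $T^{-\lambda_y}$.

\smallskip
\noindent(P) \emph{Suppose that the marks on the lines of a piece $P$ of $K$ are sinks, none of them minimal. If $|P|=2$, we may take $e_K=1-\sum_{y}(1-\lambda_y)$, where $y$ runs over those of these sinks which belong to $\cT$. If $|P|=3$ and there is a single sink $y$, with $\lambda_y\ge1-5\kappa$, we may take $e_K=\frac34$.}

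Let $j\ge1$ be the number of these sinks. Times are monotone along each line of $P$. So the times of the sinks lie in the interval, of length $D$, spanned by the vertices of $P$. Fix all these times, and sum over the internal momenta of $P$ before Step 3.

Since the $p_y$ are fixed, the sinks add only affine terms to the phase. Their cutoffs are bounded in $\W$. The bound $C^j\la D\ra^{-2}$ of Lemma~\ref{piece} thus remains true. For $|P|=2$, the integral over the fixed times is at most $C^j$ times
\[
\alpha^2T\int_{D\lesssim T}\la D\ra^{-2}D^j\,dD\lessapprox T^{j-1}.
\]
In Step 3 the times of the sinks were counted as $T^j$. So we gain $T^{-1}$ and give up the conditions on the $\Omega_y$. The rest of $K$ is counted by Lemma~\ref{vol} with $e=0$.

For $|P|=3$, the added linear terms have coefficients $O(T|p_y|)=O(NT^{5\kappa})$. They multiply each function $\Psi$ in \eqref{Psi} by at most $C(NT^{5\kappa})^{2d}$. The second bound in \eqref{w} then holds with a loss $\lessapprox T^{20d\kappa}$, uniformly in the external momenta. The net exponent is at least $1-20d\kappa-5\kappa\ge\frac34$.

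\subsection{The choice of the exponents}
A \emph{link} is a component without the root which has one source and one sink. A \emph{tree sink} is the sink of an element of $\cT$.

\begin{lemma}\label{gamma}
We can achieve $e_K\ge\gamma_K+\frac\kappa2(\nu_K-1)_+$, where $\gamma_K$ is the following affine function of the $\lambda_v$.
\begin{itemize}
\item[(a)] Let $\nu_K\ge1$. If $K$ is a link with sink $y$, then $\gamma_K=\frac12+\frac\kappa2-\frac1{10}(1-\lambda_y)$. Otherwise $\gamma_K=\frac12$.
\item[(b)] Let $\nu_K=0$, and let $K$ have no root, one source and at most two tree sinks. Then $\gamma_K=1-\sum_{y\in Y_K}(1-\lambda_y)$, where $Y_K$ is a single sink of $K$ or a set of tree sinks of $K$.
\item[(c)] Let $\nu_K=0$, and let the marks of $K$ be an exit, a sink $y$, and the two halves of one $v\in\cS$. Then $\gamma_K=1-\lambda_v$ or $\gamma_K=\lambda_y$.
\item[(d)] In all other cases $\gamma_K=0$.
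\end{itemize}
\end{lemma}

\begin{proof}
(a) Lemma~\ref{vol}(i) suffices unless $K$ is a link with $\nu_K=1$ and $\lambda_y\ge1-5\kappa$. In that case we use (W) if $y$ is minimal. If it is not and $K$ has a piece, this piece carries $y$ and we use (P). If $K$ has no piece we use Lemma~\ref{vol}(ii).

(b) The component has a sink, since $H$ has no bridge. If some sink is minimal we use (W). This is always so if $K$ is a circle, as the earliest sink shows. Otherwise $K$ has a piece with two vertices, by Lemma~\ref{comb}(ii). The source lies on the reference line, so (P) applies.

(c) Up to sign and a constant, $q_v$ is the difference of the momenta at the two halves of $v$. The condition on $\Omega_v$ has not been used, since $v\notin\cT$. If $q_v$ is not constant, Lemma~\ref{vol}(iii) shows that this condition gives a factor $T^{\lambda_v-1}$.

If $q_v$ is constant, cutting $K$ at the two halves of $v$ separates it into two parts. One contains the exit and the other contains $y$, because $v$ is not a cut vertex of the skeleton. If $y$ is minimal we use (W). This is so if the part of $y$ contains no vertex, since both neighbors of $y$ are then $v$.

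Otherwise, the vertices of the part of $y$ keep degree $4$ until one of its two boundary lines is deleted, and then the other one is a bridge. From then on, the blocks which meet this part lie inside it. By Lemma~\ref{comb}(ii) it contains a piece with two vertices. The only mark on this piece is $y$, and we use (P).
\end{proof}

\begin{proposition}\label{gain}
With these choices, $g\ge\kappa r/8$.
\end{proposition}

\begin{proof}
If $\cS$ is empty this follows from Lemma~\ref{gamma}(a). Assume it is not. Every node of $H$ has degree at least $2$, so there are at most $|\cS|$ components, and $r\le2|\cS|+\sum(\nu_K-1)_+$. It therefore suffices to prove
\begin{equation}\label{aim}
\sum_{v\in\cS\setminus\cT}\big(2\lambda_v-\tfrac12\big)+\sum_{v\in\cT}\big(\tfrac12-\lambda_v\big)+\sum_K\gamma_K\ \ge\ \frac\kappa4|\cS| .
\end{equation}

\step{Step 1: reduction to two scales.}
For $\vartheta\in[\lambda_0,1]$, call $v$ \emph{high} if $\lambda_v>\vartheta$ and \emph{low} otherwise. Replace $\lambda_v$ by $1$ if $v$ is high and by $\lambda_0$ if $v$ is low. Averaging over $\vartheta$ restores $\lambda_v$, and the left-hand side of \eqref{aim} is affine. So it suffices to treat these two values, with $\cT$ and the functions $\gamma_K$ unchanged.

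A \emph{cluster} is a connected component of the graph formed by the nodes of $H$ and the low edges. Since $\cT$ is minimal, its low edges span each cluster. The number of high edges of $\cT$ is thus the number of clusters minus one.

Consider a cluster with $i$ high sources, $j$ high sinks, $a$ low edges outside $\cT$ and $b$ low edges in $\cT$. It has $b+1$ nodes. A high edge contributes $\frac32$ to \eqref{aim}, or $\frac32-2$ if it lies in $\cT$. We assign $\frac{21}{20}$ to its source and $\frac9{20}$ to its sink, and we assign $-2$ to each cluster without the root. Low edges contribute $\frac12-2\kappa$ outside $\cT$ and $\kappa$ in $\cT$.

At these values $\gamma_K\ge-2\kappa$. Moreover $\gamma_K<0$ only in case (b) with two sinks, so only at nodes of degree at least $3$. The cluster has at most $\sum(\deg K-2)=2a+i+j-2$ such nodes. Its share of the left-hand side of \eqref{aim} is therefore at least
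\begin{equation}\label{share}
\Theta+\kappa b-2\kappa(3a+i+j-2),\qquad
\Theta=\tfrac{21}{20}i+\tfrac9{20}j-2\cdot\one_{\text{no root}}+\tfrac12a+\sum_K(\gamma_K)_+ .
\end{equation}
Call a cluster \emph{thin} if it has no root, $i=j=1$ and $a=0$. We claim that $\Theta\ge\frac\kappa2$ for thin clusters, and $\Theta\ge\frac1{20}(i+j+a)$ for all others. In both cases the share \eqref{share} is then at least $\frac\kappa4(i+j+a+b)$, which gives \eqref{aim}.

\step{Step 2: proof of the claim.}
The claim is clear for the cluster of the root. Any other cluster has an exit, so $i\ge1$. Also $i+j\ge2$, since $H$ has no bridge. The claim holds without the sum over $K$ if $i\ge2$, or $j\ge3$, or $(i,j)=(1,2)$ and $a\ge1$, or $(i,j)=(1,1)$ and $a\ge2$. Two cases remain. In both, unless the cluster is thin, it suffices to find one node with $\gamma_K\ge\frac25$. Every node with $\nu_K\ge1$ has this property.

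\smallskip
\emph{Case 1: $i=1$, $j\le2$, $a=0$.} The $b+1$ nodes share $b+1$ sources, so each has exactly one. They share $b$ low sinks, so some node $K$ has none. It has at most two sinks, all high. If $\nu_K=0$, then $\gamma_K=1$ by (b). If $\nu_K\ge1$, then $\gamma_K\ge\frac12$. In a thin cluster $K$ is a link, and so $\gamma_K\ge\frac12+\frac\kappa2$, which gives $\Theta\ge\frac\kappa2$.

\smallskip
\emph{Case 2: $i=j=a=1$.} We may assume that $\nu_K=0$ for all nodes. If $b=0$, the only node is of type (c), with $v$ low and $y$ high. So $\gamma_K\ge\frac12$. If $b\ge1$, the $b+1$ nodes share $b+2$ sources, so $b$ of them have a single source. There are only $b$ low tree sinks, so one of these nodes has at most one. It also has at most one high sink. Thus (b) applies to it, and gives $\gamma_K\ge\lambda_0$.
\end{proof}

\subsection{Summation}
Contracting each run to a point leaves a graph with $O(r)$ vertices, and $r\lesssim N$. So there are at most $N^{Cr}\prod C^{m}$ configurations with a given $r$ and with runs of given lengths $m$. There are $O(r)$ runs, and $\sum_mC^m/m!<\infty$. By \eqref{basic} and Proposition~\ref{gain}, the skeletons with at least one vertex contribute at most
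\[
\sum_{r\ge1}\big(N^CT^{-\kappa/8}\big)^r\lesssim T^{-\kappa/10},
\]
if $\epsilon$ is small enough in terms of $d$. This proves Theorem~\ref{cont}.\qed

\section{Proof of Theorem~\ref{main}: convergence of (NLS) to (KZ)}\label{approx}

Take $c<\min(\epsilon,\kappa/5)$. Then $\log L\le N^{1/2}$, so that $\eta^{-N}$ is smaller than any power of $1/L$ for each fixed $\eta>1$. In this section exponents of $L$ may depend on $n$, $\tau_*$ and $A$. We may assume that $A$ is large. A statement holds \emph{with high probability} if it fails with probability $O(L^{-A-1})$.

\step{Step 1: the approximate solution.}
Multiply the Fourier coefficients of the datum by $\chi(k/L)$, so that the spectrum becomes $\phi=\chi(\cdot/L)^2\nin$. This changes the spectrum, the constant $\fm$ and, with high probability, the datum by less than any power of $1/L$. We form the series \eqref{series} for this truncated datum.

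Let $\delta'=\delta/4$ and
\[
\Phi(\zeta)=-\delta'\log\big(1-(1-e^{-1/\delta'})\zeta\big).
\]
This function has real coefficients, fixes $0$ and $1$, and maps the closed unit disc into $U$. Choose $\eta>1$ such that $\Phi$ is holomorphic near the disc $|\zeta|\le\eta^2$ and maps it into $U$. Define $b_l$ by the formal identity
\[
\sum_lb_l\zeta^l=\sum_lJ_l\Phi(\zeta)^l .
\]
For $l_1,l_2\le N$, the number $\E\,b_{l_1}\overline{b_{l_2}}$ is a Taylor coefficient of $F(\Phi(\zeta_1),\Phi(\zeta_2))$. Let $\tilde a=\sum_{l\le N}b_l$. Cauchy's estimates give, for all $t$ and $k$,
\begin{equation}\label{moments}
\E|b_l|^2\lesssim\eta^{-4l},\qquad\E|\tilde a|^2=F(1,1)+O(\eta^{-N}),\qquad\E\,\tilde a\,\overline{b_0}=F(1,0)+O(\eta^{-N}).
\end{equation}

Each $b_l$ is a Gaussian polynomial of degree at most $2l+1$, supported in $|k|\le(2N+1)L$. Recall the hypercontractivity inequality $\|f\|_{L^s}\lesssim(s-1)^{\deg f/2}\|f\|_{L^2}$ for $s\ge2$ \cite[Theorem 5.10]{Jan}. With $s=1+\eta$ it gives $\|b_l\|_{L^s}\lesssim\eta^{-l}$.

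Let $M=\max_{l\le N}\sup_{t,k}\eta^l|b_l(t,k)|$, and suppose $M\ge1$. The series $\sum b_l\zeta^l$ formally solves \eqref{modes} with coupling $\alpha\Phi(\zeta)$. Hence $\eta^l|\partial_tb_l|\le L^CM^3$. So some $\eta^l|b_l(\cdot,k)|$ exceeds $M/2$ on an interval of length $L^{-C}M^{-2}$, and
\[
M^{s-2}\le L^C\sum_{l,k}\int_I|\eta^lb_l(t,k)|^s\,dt .
\]
By Markov's inequality, $M\le L^C$ with high probability.

The error made by $\tilde a$ in \eqref{modes} consists of terms of degree larger than $N$ in $\zeta$, evaluated at $\zeta=1$. It is therefore $O(L^C\eta^{-N})$. Thus the function $v=L^{-d/2}\sum\tilde a_k(t)e^{i(k\cdot x-|k|^2t)}$ solves
\begin{equation}\label{wick}
i\partial_tv+\Delta v=\alpha(|v|^2-2\fm)v
\end{equation}
up to an error $O(L^C\eta^{-N})$ in $H^d$. Fix a large power $B$ of $L$ which bounds $|I|$, $\fm$, $\|v\|_\infty^2$, $\|\partial_tv\|_\infty^2$, and the frequencies of $v^2$ and $|v|^2$. Let $\Lambda=B^5$.

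\step{Step 2: derivatives with respect to the datum.}
Add to the datum $\vartheta$ times an independent Gaussian field with spectrum $\phi'=\Lambda^{-d-1}\chi(\cdot/2\Lambda)$, where $\vartheta\in[-1,1]$. Since $\|\phi'\|_X\lesssim\Lambda^{-1}$, Theorem~\ref{cont} applies to the spectrum $\phi+\vartheta^2\phi'$. So the first bound in \eqref{moments} holds uniformly in $\vartheta$.

Now $b_l$ is a polynomial of degree at most $2l+1$ in $\vartheta$, and $\fm$ changes only at second order. By Bernstein's inequality, the derivative of $b_l$ at $\vartheta=0$ has $L^2$ norm $\lesssim(2l+1)\eta^{-2l}$.

Let $f$ be one of the functions $e^{ik\cdot x}$ or $ie^{ik\cdot x}$ with $|k|\le\Lambda$, and let $D_f$ be the derivative with respect to the datum in the direction $f$. Averaging over the added field gives $\E|D_fb_l|^2\le L^C\eta^{-4l}$. So with high probability $\int_I|D_fb_l|\,dt\le L^C\eta^{-l}$ for all $f$, all $l\le N$ and all modes. The equations for the $D_fb_l$ are linear, with coefficients controlled by $M$, and they turn this into a bound uniform in $t$. Consequently $D_fv$ has size at most $L^C$, equals $f$ at $t=0$, and solves
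\begin{equation}\label{lin}
i\partial_tw+\Delta w=2\alpha(|v|^2-\fm)w+\alpha v^2\bar w
\end{equation}
up to an error $O(L^C\eta^{-N})$.

\step{Step 3: the linearized flow.}
Let $\mathcal U(t,t')$ be the real-linear flow of \eqref{lin}. Let $\mathcal M(t_1)$ be the supremum of its norm on $L^2$ for $t,t'\le t_1$. By Step 2 and Duhamel's formula, for $t\le t_1$ the norm of $\mathcal U(t,0)$ on frequencies $|k|\le\Lambda$ is at most $L^C(1+\eta^{-N}\mathcal M(t_1))$.

Now let $\|w(0)\|_2=1$, with frequencies in $\Lambda'\le|k|<2\Lambda'$ for some $\Lambda'\ge\Lambda$. The $j$-th term of the Dyson series for \eqref{lin} has norm at most $(CB^2)^j/j!$, and changes $|k|$ by at most $jB$. So the part of $w(t)$ outside $\Lambda'/2\le|k|\le4\Lambda'$ has norm at most $1/\Lambda'$. The energy
\[
\int|\nabla w|^2+2\alpha(|v|^2-\fm)|w|^2+\alpha\Re(v^2\bar w^2)
\]
has time derivative $O(B\|w\|_2^2)$. It follows that
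\[
\sup_I\|w\|_2^2\lesssim1+\Lambda'^{-2}\sup_I\|\nabla w\|_2^2\lesssim1+\Lambda'^{-2}B^2\sup_I\|w\|_2^2 ,
\]
and so $\sup_I\|w\|_2\lesssim1$. By almost orthogonality of the dyadic parts, $\mathcal U(t,0)$ has norm $O(1)$ on frequencies $|k|\ge\Lambda$.

The flow preserves the symplectic form $\Im\int w_1\overline{w_2}$. Hence $\mathcal U(t,0)$ and its inverse have the same norm, and
\[
\mathcal M(t_1)\le L^C\big(1+\eta^{-N}\mathcal M(t_1)\big)^2 .
\]
By continuity in $t_1$ we get $\mathcal M\le L^C$ on $I$. Differentiating \eqref{lin} in $x$ and using Duhamel's formula, we obtain a bound of the same form on $H^d$.

\step{Step 4: conclusion.}
The function $e^{2i\alpha\fm t}u$ solves \eqref{wick} exactly. Its difference $w$ with $v$ solves \eqref{lin} with a forcing term whose $H^d$ norm is at most
\[
L^C\big(\eta^{-N}+\|w\|_{H^d}^2+\|w\|_{H^d}^3\big).
\]
Initially $w$ is smaller than any power of $1/L$. By Step 3 and a continuity argument, with high probability $u$ exists on $I$ and $w$ remains that small. Since $u$ stays bounded, it remains smooth. This proves the bound on the probability of $\mathcal E$, and shows that $|a_k-\tilde a_k|\le L^{-1}$ with high probability.

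On the exceptional set we use $|a_k(t)|^2\le\sum_{k'}|a_{k'}(0)|^2$ and $\|\tilde a_k\|_{L^s}\lesssim1$. For $A$ large, this set contributes $O(L^{-1})$ to the expectations. Finally we combine \eqref{moments} with Theorem~\ref{cont}(iii). At $(z_1,z_2)=(1,1)$ we have $n_{12}=n$, which gives \eqref{main1}. At $(1,0)$ we have $n_{12}(\tau)=\nin\exp\int_0^\tau\sigma^+[n]$, which gives \eqref{main2}.\qed

\begin{thebibliography}{99}

\bibitem{Bar} A. Barvinok, \emph{Combinatorics and complexity of partition functions}, Algorithms and Combinatorics 30, Springer, 2016.

\bibitem{BC} Y. Bruned, V. Clarisse, \emph{Kruskal-style algorithm for cubic Schr\"odinger equation molecule reduction}, arXiv:2603.23298.

\bibitem{BGHS1} T. Buckmaster, P. Germain, Z. Hani, J. Shatah, \emph{Effective dynamics of the nonlinear Schr\"odinger equation on large domains}, Comm. Pure Appl. Math. 71 (2018).

\bibitem{BGHS2} T. Buckmaster, P. Germain, Z. Hani, J. Shatah, \emph{Onset of the wave turbulence description of the longtime behavior of the nonlinear Schr\"odinger equation}, Invent. Math. 225 (2021).

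\bibitem{CG1} C. Collot, P. Germain, \emph{On the derivation of the homogeneous kinetic wave equation}, Comm. Pure Appl. Math. 78 (2025).

\bibitem{CG2} C. Collot, P. Germain, \emph{Derivation of the homogeneous kinetic wave equation: longer time scales}, J. Funct. Anal. 290 (2026).

\bibitem{DH0} Y. Deng, Z. Hani, \emph{On the derivation of the wave kinetic equation for NLS}, Forum Math. Pi 9 (2021).

\bibitem{DH1} Y. Deng, Z. Hani, \emph{Full derivation of the wave kinetic equation}, Invent. Math. 233 (2023).

\bibitem{DH2} Y. Deng, Z. Hani, \emph{Derivation of the wave kinetic equation: full range of scaling laws}, arXiv:2301.07063.

\bibitem{DH3} Y. Deng, Z. Hani, \emph{Long time justification of wave turbulence theory}, arXiv:2311.10082.

\bibitem{EY} L. Erd\H{o}s, H.-T. Yau, \emph{Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation}, Comm. Pure Appl. Math. 53 (2000).

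\bibitem{FGH} E. Faou, P. Germain, Z. Hani, \emph{The weakly nonlinear large-box limit of the 2D cubic nonlinear Schr\"odinger equation}, J. Amer. Math. Soc. 29 (2016); arXiv:1308.6267.

\bibitem{Jan} S. Janson, \emph{Gaussian Hilbert spaces}, Cambridge Tracts in Mathematics 129, Cambridge University Press, 1997.

\bibitem{LS} J. Lukkarinen, H. Spohn, \emph{Weakly nonlinear Schr\"odinger equation with random initial data}, Invent. Math. 183 (2011).

\bibitem{Naz} S. Nazarenko, \emph{Wave turbulence}, Lecture Notes in Physics 825, Springer, 2011.

\bibitem{Wyld} H. W. Wyld, \emph{Formulation of the theory of turbulence in an incompressible fluid}, Ann. Physics 14 (1961).

\bibitem{ZLF} V. E. Zakharov, V. S. L'vov, G. Falkovich, \emph{Kolmogorov spectra of turbulence I: wave turbulence}, Springer, 1992.

\end{thebibliography}
\end{document}
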